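\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Mass}{Mass}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\rad}{rad}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
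\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\title{The secondary term in the average size of 2-Selmer groups\\ of elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global function field of characteristic at least $5$ with constant field $\F_q$. We show that the 2-Selmer groups of the elliptic curves of height $d$ over $K$ have average size $3+\kappa q^{-d}+O(q^{-(14/5-\eps)d})$, and we express $\kappa$ in terms of central values of quadratic $L$-functions. The constant $\kappa$ is negative for $\F_q(t)$ and positive for some other fields.
\end{abstract}

\section{Introduction}

The 2-Selmer group $\Sel_2(E)$ of an elliptic curve $E$ over a global field $K$ is a finite group containing $E(K)/2E(K)$. Bhargava and Shankar \cite{BS} proved that its average size is $3$ when the elliptic curves over $\mathbb Q$ are ordered by height.

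Over the function field of a curve over $\F_q$, of characteristic at least $5$, H\`{\^o}, L\^e H\`ung and Ng\^o \cite{HLN} bounded this average above and below, for $q$ not too small, by quantities tending to $3$ as $q\to\infty$. Achenjang \cite{Ach} gave an upper bound of the same kind in every characteristic. Bhargava, Shankar and Wang \cite{BSW2} have since shown that the average tends to exactly $3$ over every global field of characteristic not $2$ or $3$.

The next term has been studied over $\mathbb Q$. Shankar and Taniguchi \cite{ST} proved that the sum of $|\Sel_2(E)|$ over the curves of height at most $X$, whose main term has order $X^{5/6}$, has a second term $cX^{3/4}$, with an error $O(X^{3/4-1/3804+\eps})$. They do not evaluate $c$, the main obstacle being that local solubility of a binary quartic form is not invariant under multiplication by units.

In this paper we find the second term over function fields, together with its constant.

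\begin{thm*}
Let $K$ be a global function field of genus $g$ and characteristic at least $5$, with constant field $\F_q$. The average size of the 2-Selmer groups of the elliptic curves of height $d$ over $K$ is
\[
3+\kappa\, q^{-d}+O\big(q^{-(14/5-\eps)d}\big),\qquad
\kappa=\frac{q^{1-g}\zeta_K(10)}{2}\sum_{\chi^2=1}\Lambda(\chi)L(\tfrac12,\chi),
\]
where $\chi$ runs over idele class characters and $\Lambda(\chi)$ is an explicit positive Euler product. We have $\kappa<0$ for $K=\F_q(t)$, and there are fields with $\kappa>0$.
\end{thm*}

The precise statements are in subsection \ref{subsec:results}. With $X=q^{12d}$, the two terms correspond to $X^{5/6}$ and $X^{3/4}$, and the error to $X^{3/5+\eps}$. We do not claim that $3/5$ is optimal. The curves with a rational point of order two suggest $1/2$ as the natural limit, and we do not reach it. We also do not treat characteristics $2$ and $3$, or prove that $\kappa\neq0$ for every $K$.

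The proof applies Poisson summation to binary quartic forms on a truncation of $\Bun_{\PGL_2}$. This follows the method of Shintani \cite{Shi} for binary cubic forms, and Yukie \cite{Yuk} found the exponents $5/6$ and $3/4$ as poles of a zeta integral for binary quartics. Two further ideas appear in \cite{ST}: the Selmer condition is expanded in an infinite series of periodic functions, and the tail of the resulting sieve is bounded using quartic fields, as already in \cite{BS}. We ask the expansion to hold only at the level of orbital integrals. An Euler characteristic argument on the tree, as in \cite{Kot}, then gives explicit terms with small Fourier transforms. The averaging over the modulus on the dual side is modelled on \cite{BTT}. Secondary terms for cubic function fields are studied in \cite{Zhao,Ahl,Kur}.

\paragraph{Notations:} $k=\F_q$ has characteristic at least $5$, $C$ is a smooth, projective, geometrically connected curve of genus $g$ over $k$, $K=k(C)$, $\A$ is the ring of adeles of $K$, and $G=\PGL_2$. For a divisor or a finite set of places $D$ we put $|D|=q^{\deg D}$, and $q_v=|v|$. Implied constants may depend on $C$ and $\eps$, but never on a place.

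We write $A\lesssim B$ if $A\ll q^{\eps d}B$ for all $\eps>0$. If $D=\sum n_vv$ is effective of degree $O(d)$, then $\prod(1+n_v)^{O(1)}\lesssim1$, and there are $\lesssim1$ effective divisors of degree $O(d)$ supported on $D$. Also $\sum|D|^{-1}\lesssim1$, summed over all such $D$. We use these bounds freely.

Characters $\chi$ of $\A^\times/K^\times$ always satisfy $\chi^2=1$, and $\cond\chi$ is the norm of the conductor. By the Riemann hypothesis for curves and the functional equation, for $s$ in a fixed compact set free of poles,
\begin{equation}\label{eq:lindelof}
L(s,\chi)\ll(\cond\chi)^{\max(0,1/2-\operatorname{Re}s)+\eps}.
\end{equation}

\section{Elliptic curves over $K$}

\subsection{Height}

Every elliptic curve over $K$ has a model $E_{a,b}:y^2=x^3+ax+b$, where $\cL$ is a line bundle on $C$, $(a,b)\in H^0(\cL^4)\times H^0(\cL^6)$, $\Delta=-(4a^3+27b^2)\ne0$, and $(a,b)$ is \emph{minimal}: no place has both $v(a)\ge4$ and $v(b)\ge6$. The curve determines $\cL$, and its height is $d=\deg\cL$; see \cite[section 2]{HLN}.

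Let $\AS(\cL)$ be the average of $|\Sel_2(E)|$ over the curves with line bundle $\cL$, each weighted by $1/|\Aut E|$, and let $\AS(d)$ be the same average over the curves of height at most $d$. A curve comes from $(q-1)/|\Aut E|$ minimal pairs, so $\AS(\cL)$ is the unweighted average over minimal pairs. By Riemann--Roch and M\"obius inversion, the number of these pairs is
\begin{equation}\label{eq:curves}
q^{10d+2-2g}\zeta_K(10)^{-1}+O(q^{2d}).
\end{equation}

\subsection{Statements of the main theorems}\label{subsec:results}

For a place $v$, put $z=q_v^{-1}$ and
\begin{align*}
\alpha_v&=(1-z)\Big(\frac{z^2}{4}+\frac{z^2}{4(1+z)^2}+\frac{z^3}{2}+\frac{z^5+z^6}{4}+\frac{z^8}{2}\Big),\\
\beta_v&=(1-z)\Big(\frac{z^2}{2(1+z)}+\frac{z^3}{2}+\frac{3(z^4+z^5+z^6)}{8}+\frac{z^7}{2}+z^9\Big).
\end{align*}
If $\chi$ is ramified at $v$, let $\lambda_v(\chi)=\alpha_v$. Otherwise let $\eta=\chi(v)q_v^{-1/2}$ and
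\[
\lambda_v(\chi)=(1-z^2)(1-z^9)-(1-\eta)(\alpha_v+\eta\beta_v).
\]
Define
\begin{equation}\label{eq:kappa}
\Lambda(\chi)=\prod_v\lambda_v(\chi),\qquad
\kappa=\frac{q^{1-g}\zeta_K(10)}{2}\sum_{\chi}\Lambda(\chi)L(\tfrac12,\chi).
\end{equation}
The sum includes the trivial character. It converges absolutely, because $0<\Lambda(\chi)\le(\cond\chi)^{-2}$ by \eqref{eq:lambda-bounds} below.

\begin{thm}\label{thm:main}
For every $\eps>0$, as $d=\deg\cL\to\infty$,
\[
\AS(\cL)=3+\kappa\,q^{-d}+O\big(q^{-(14/5-\eps)d}\big).
\]
\end{thm}

\begin{cor}
We have
$\displaystyle\AS(d)=3+\frac{1-q^{-10}}{1-q^{-9}}\,\kappa\,q^{-d}+O\big(q^{-(14/5-\eps)d}\big)$.
\end{cor}

\begin{proof}
Multiply by \eqref{eq:curves} and sum over $\cL$. There are equally many line bundles of each degree.
\end{proof}

\begin{thm}\label{thm:sign}
If $C=\PP^1$, then $\kappa<0$. If $C$ has genus one, $|C(k)|$ is even and $q\ge19$, then $\kappa>0$.
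\end{thm}

In these cases $q^{-d}$ is the exact rate of convergence to $3$. Section \ref{sec:local} expands the local Selmer condition and bounds the Fourier transform of each term. Section \ref{sec:poisson} gives the Poisson formula, section \ref{sec:density} estimates the error terms of the sieve, and section \ref{sec:counting} proves the two theorems.

\section{Binary quartic forms}\label{sec:local}

\subsection{Invariants and orbits}

Let $V$ be the space of forms $f=c_0x^4+c_1x^3y+c_2x^2y^2+c_3xy^3+c_4y^4$, on which $G$ acts by substitution twisted by $\det^{-2}$. The invariants are
\[
a=-\tfrac13(12c_0c_4-3c_1c_3+c_2^2),\qquad
b=-\tfrac1{27}(72c_0c_2c_4+9c_1c_2c_3-27c_0c_3^2-27c_4c_1^2-2c_2^3).
\]
The Weierstrass form $f_{a,b}=y(x^3+axy^2+by^3)$ has invariants $(a,b)$. We call $f$ \emph{separable} if $\Delta\ne0$, and \emph{soluble} over a field if it takes a square value, possibly zero, at a nonzero vector.

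We use the following classical facts; see \cite[section 3]{BS} and \cite[section 5]{BSW2}. Let $F\supset k$ be a field, and let $E=E_{a,b}$ be an elliptic curve over $F$. A form with invariants $(a,b)$ has stabilizer $E[2]$, and its roots form an $E[2]$-torsor. This embeds the set of $G(F)$-orbits with invariants $(a,b)$ in $H^1(F,E[2])$, sending $f_{a,b}$ to $0$. The soluble orbits correspond to $E(F)/2E(F)$. For $F=K$, the everywhere locally soluble orbits correspond to $\Sel_2(E)$.

For the rest of this section $F=K_v$, with ring of integers $\cO$, uniformizer $\varpi$ and a nonsquare unit $u_0$. We put $Q=q_v$ and $z=1/Q$, and give $\cO$ and $G(\cO)$ volume one. We write $[n_0,\dots,n_4]$ for the lattice of forms with $v(c_i)\ge n_i$. Let
\[
r=\min\big(v(a)/2,\ v(b)/3\big),
\]
and let $s_v$ be the indicator function of the soluble separable forms with $0\le r<2$.

For a function $\varphi$ on $V(F)$, let $\Orb\varphi(f)=\int_{G(F)}\varphi(\gamma f)\,d\gamma$, a function of separable $f$. For a $G(F)$-invariant function $\Psi$, let
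\[
\Mass\Psi=\int_{F^2}\frac1{|E_{a,b}[2](F)|}\sum_f\Psi(f)\,da\,db,
\]
where $f$ runs over the orbits with invariants $(a,b)$. The Jacobian of $(\gamma,a,b)\mapsto\gamma f_{a,b}$ is a constant in $k^\times$, so the change of variables of \cite[section 3]{BS} reads
\begin{equation}\label{eq:jac}
\int_{V(F)}\varphi\Psi\,df=(1-z^2)\Mass(\Psi\Orb\varphi).
\end{equation}
For a character $\chi$ of $F^\times/F^{\times2}$, the measure $\chi(f(x,1))|f(x,1)|^{-1/2}dx$ on $\PP^1(F)$ depends equivariantly on $f$. Its total mass $P_\chi(f)$, the \emph{period}, is therefore invariant. If $\varphi$ is $G(\cO)$-invariant, averaging over $G(\cO)$ and using \eqref{eq:jac} gives
\begin{equation}\label{eq:period}
\frac1{1-z}\int_{V(F)}\varphi\,\chi(c_4)|c_4|^{-1/2}\,df=\Mass(P_\chi\Orb\varphi).
\end{equation}

\subsection{Integral models}

Fix a separable $f$. At a vertex $G(\cO)\gamma$ of the tree of $G(F)$, the form $\gamma f$ is defined up to $G(\cO)$. Write it as $\varpi^jf_0$ with $f_0$ integral and with nonzero reduction $\bar f_0$. We call $j$ the \emph{valuation} at the vertex, and call the vertex a \emph{model} if $j\ge0$. Always $j\le r$. Let $\ell=\ell(f)$ be the largest valuation at any vertex. The neighbours of a vertex correspond to the rational points of $\PP^1$ over the residue field. At the neighbour in the direction $x=0$, the coefficients become
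\begin{equation}\label{eq:step}
(\varpi^2c_0,\ \varpi c_1,\ c_2,\ \varpi^{-1}c_3,\ \varpi^{-2}c_4).
\end{equation}

\begin{lem}\label{lem:tree}
If $f$ has a model, then its models form a subtree with $\ll(1+v(\Delta))Q^{\fl{r/2}}$ vertices, and with one vertex if $v(\Delta)\le1$. Moreover $|P_\chi(f)|\ll(1+v(\Delta))Q^{\fl r/2}$.
\end{lem}

\begin{proof}
If both ends of a path of length $n$ are models, then in suitable coordinates $f\in[0,0,0,n,2n]$. So the whole path consists of models. Also $2n\le v(\Delta)$, since $\Delta$ lies in the ideal $(c_4,c_3^2)$.

Fix a model as origin. Call a vertex \emph{inner} if every step leading to it is in the direction of a root of $\bar f_0$. Each such step follows a root of $f$, so the inner vertices lie on at most four rays. A step in any other direction lowers the valuation by $2$, and so does every later step away from the origin. This gives the bound for the number of models.

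The non-root directions at inner vertices partition $\PP^1(F)$, apart from the roots of $f$. At a vertex of valuation $j$, each has measure $Q^{j/2-1}$ for $|f(x,1)|^{-1/2}dx$. For $n\ge0$ there are $\ll1+v(\Delta)+n$ inner vertices of valuation at least $-n$. The bound for $P_\chi$ follows.
\end{proof}

We name four shapes that $f_0$ may have at a vertex, up to $G(\cO)$. In the rest of this subsection $c_i$ denotes a coefficient of $f_0$.
\begin{itemize}\setlength{\itemsep}{0pt}
\item \emph{Anisotropic}: $\bar f_0$ has no rational root.
\item \emph{Toric}: $f_0=c_0x^4+c_2x^2y^2+c_4y^4$ with $v(c_2)=0<v(c_0c_4)$. Here $v(\Delta(f_0))=v(c_0c_4)$.
\item \emph{Eisenstein}: $f_0\in[0,1,1,1,1]$ with $v(c_0)=0$ and $v(c_4)=1$.
\item \emph{Balanced}: $f_0\in[0,1,1,2,2]$ with $v(c_0)=0$ and $v(c_4)=2$.
\end{itemize}
The vertices of valuation at least $j$ form a subtree, so \eqref{eq:step} shows that a vertex with one of these shapes has valuation $\ell$. It is the only such vertex in the anisotropic and Eisenstein cases. In the balanced case there are exactly two, both balanced. In the toric case the others are its diagonal translates, which change $(v(c_0),v(c_4))$ by multiples of $(2,-2)$ and keep both entries nonnegative.

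\begin{lem}\label{lem:shapes}
If $f$ has none of the four shapes, it has a root in $\PP^1(F)$. We have $r=\ell+1$ if $f$ is balanced, and $\fl r=\ell$ otherwise.
\end{lem}

\begin{proof}
Take a vertex of valuation $\ell$. Suppose first that $\bar f_0$ has no root of multiplicity three or more. Then $r=\ell$. Either $f_0$ is anisotropic, or $\bar f_0$ has a simple rational root, which lifts, or it has a rational double root. In the last case, complete the square so that $c_1\equiv c_3\equiv c_4\equiv0$ and $c_2$ is a unit. Now alternately remove $c_1$ by a substitution $y\mapsto y+ux$ and $c_3$ by a substitution $x\mapsto x+u'y$, using Hensel's lemma. Each round raises the valuation of the remaining odd coefficient by at least $v(c_0c_4)>0$, so $f_0$ is toric.

Otherwise move the multiple root to $x=0$. If it is a triple root, there is also a simple rational root. By \eqref{eq:step} and the maximality of $\ell$, we have $v(c_3)=1$ or $v(c_4)\le2$, and then $r-\ell\in\{\frac13,\frac12,\frac23\}$. If it is a quadruple root and $v(c_4)=1$, then $f_0$ is Eisenstein and $r-\ell=\frac12$. If $v(c_4)\ge2$ and $v(c_3)=1$, the neighbour has valuation $\ell$ and a triple root. In the remaining case maximality forces $v(c_4)=2$, so $f_0$ is balanced. Over $F(\sqrt\varpi)$ the form $f_0/\varpi$ is then equivalent to one with reduction $\bar c_0x^4+\overline{(c_2/\varpi)}x^2y^2+\overline{(c_4/\varpi^2)}y^4$. This has no triple root, so $r-\ell=1$.
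\end{proof}

\begin{prop}\label{prop:insoluble}
A soluble form with $r\ge0$ has a model. The insoluble forms with $\ell\ge0$ and $r<2$ are the following.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[\rm(a)] $\ell=0$, toric, with $c_2$ a nonsquare and $v(c_0)$, $v(c_4)$ both odd.
\item[\rm(b)] $\ell=0$, anisotropic, with $\bar f_0$ equal to $u_0$ times a square.
\item[\rm(c)] $\ell=0$, Eisenstein, with $c_0$ a nonsquare.
\item[\rm(d)] $\ell=0$, balanced, with $c_0$ and $c_4$ nonsquares.
\item[\rm(e)] $\ell=1$, anisotropic.
\item[\rm(f)] $\ell=1$, toric, with $\varpi c_0$, $\varpi c_4$, $-c_0c_2$ and $-c_4c_2$ all nonsquares.
\item[\rm(g)] $\ell=1$, Eisenstein, with $\varpi c_4$ a nonsquare.
\end{enumerate}
\end{prop}

\begin{proof}
By lemma \ref{lem:shapes} we need only examine the four shapes. An Eisenstein or balanced $f_0$ takes its values exactly in the square classes of $c_0$ and $c_4$. This gives (c), (d) and (g). It also shows that balanced forms with $\ell=-1$ are insoluble, which is the first assertion.

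An anisotropic $f_0$ takes unit values on primitive vectors, which gives (e). Its reduction is separable or a multiple of a square, and a smooth genus one curve over a finite field has a point. This gives (b).

Let $f_0$ be toric and $\ell=0$. If $v(c_0)$ or $v(c_4)$ is even, we may assume $v(c_0)=0$. The conic $w^2=\bar c_0x^2+\bar c_2y^2$ then has a point with $x\neq0$, and $f$ is soluble. If both valuations are odd, one monomial always dominates, and the values fill the square classes of $c_0,c_2,c_4$. This gives (a). Finally let $\ell=1$. Cancellation between the dominant monomials can occur only if $-c_0c_2$ or $-c_4c_2$ is a square, and then $f$ has a root. Without cancellation, a value of $f$ either has odd valuation or lies in the class of $\varpi c_0$ or $\varpi c_4$. This gives (f).
\end{proof}

\subsection{Expansion of the Selmer condition}

We define several $G(\cO)$-invariant functions supported on $V(\cO)$. Let $e$ and $e^+$ be the sums of the indicator functions of the $Q+1$ translates under $G(\cO)$ of $[0,0,0,1,2]$ and $[0,0,1,1,2]$ respectively. Thus $e$ counts the neighbouring models. A finite tree has Euler characteristic one, so
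\begin{equation}\label{eq:euler}
\Orb(\one_{V(\cO)}-\tfrac12e)=\one_{\ell\ge0}.
\end{equation}
Let $\nu$ be the indicator function of the forms whose reduction is $u_0$ times a nonzero square.

Next let $T$ be the diagonal torus, let $I,J\ge1$, and put $I'=\ce{I/2}$, $J'=\ce{J/2}$. Let $\Xi$ be a $T(\cO)$-stable set of forms $c_0x^4+c_2x^2y^2+c_4y^4$ with $v(c_2)=0<v(c_0c_4)$, $v(c_0)\ge I-1$ and $v(c_4)\ge J-1$. Assume that it is defined by conditions on $c_0$, $c_2$, $c_4$ modulo $\varpi^I$, $\varpi$, $\varpi^J$. Put
\begin{equation}\label{eq:box}
U=\Xi+[I,I',1,J',J].
\end{equation}
Let $H$ be the group generated by $T(\cO)$ and the substitutions $y\mapsto y+ux$, $x\mapsto x+u'y$ with $v(u)\ge I'$, $v(u')\ge J'$. It has volume $z^{I'+J'}/(1+z)$ and preserves $U$, and the iteration in lemma \ref{lem:shapes} shows that $U=H\Xi$.

The roots of a separable element of $\Xi$ are $\pm x_1,\pm x_2$ with $|x_1|\ne|x_2|$. This is the only pairing of the roots with cross-ratio congruent to $1$. An element of $G(F)$ carrying one such form to another therefore commutes with $x\mapsto-x$, and so normalizes $T$. Let $\varphi_\Xi$ be the $G(\cO)$-average of $\one_U/\operatorname{vol}H$. We conclude that
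\begin{equation}\label{eq:boxorb}
\Orb\varphi_\Xi(f)=\#\{\gamma\in T(\cO)\backslash G(F):\gamma f\in\Xi\},\qquad
\varphi_\Xi\le2,\qquad\int\varphi_\Xi=(1+z)\operatorname{vol}\Xi.
\end{equation}

Put $\mathcal P_{2m}=\{(m,m),(m-1,m+1)\}$ and $\mathcal P_{2m+1}=\{(m,m+1)\}$. Each of the following functions is the mean of $\varphi_\Xi$ over $(i,j)\in\mathcal P_n$.
\begin{itemize}\setlength{\itemsep}{0pt}
\item For $n\ge3$, the function $\rho_n^+$ uses the conditions $v(c_0)\ge i$, $v(c_4)\ge j$, with $(I,J)=(i,j)$. Its orbital integral is $\max(0,v(\Delta)-n+1)$ on toric forms with $\ell=0$, and zero elsewhere.
\item For $n\ge4$, the function $\rho_n$ has the further condition that $c_2$ is a nonsquare.
\item For $n\ge1$, the function $f_0\mapsto\rho_n^*(\varpi f_0)$ uses $v(c_0)=i$, $v(c_4)=j$ and the conditions in (f), with $(I,J)=(i+1,j+1)$. Thus $\Orb\rho_n^*$ is the indicator function of the forms (f) with $v(c_0c_4)=n$.
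\end{itemize}
Finally, let (h) be the class of balanced forms with $\ell=1$. Let $\rho^*(f)$ be the sum of $(\one_{V(\cO)}-\frac12e)(\varpi^{-2}f)$, the indicator functions of the shapes (e) and (g), and half those of the shapes (d) and (h). Then $\Orb\rho^*$ is the indicator function of the forms that have $r\ge2$ or belong to (d), (e) or (g).

\begin{prop}\label{prop:expansion}
On separable forms,
\[
s_v=\Orb\Big(\one_{V(\cO)}-\tfrac12e-\nu+\nu e-\sum_{n\ge4}(-1)^n\rho_n-\rho^*-\sum_{n\ge1}\rho_n^*\Big).
\]
\end{prop}

\begin{proof}
By \eqref{eq:euler} and proposition \ref{prop:insoluble}, we must show that $\Orb(\nu-\nu e+\sum(-1)^n\rho_n)$ is the indicator function of (a), (b) and (c). Consider a vertex where $f$ reduces to $u_0R^2\neq0$. If $R$ is irreducible, then $e=0$ and we obtain (b). If $R$ has a double root, then $e=0$ in case (c) and $e=1$ otherwise.

It remains to consider toric forms with $\ell=0$ and $c_2$ a nonsquare. Put $N=v(\Delta)$. Counting translates with $v(c_0),v(c_4)\ge1$, we find that $\Orb\nu$ is $N/2$ if both valuations are odd, and $\ce{N/2}-1$ otherwise. Likewise $\Orb(\nu e)=\max(0,N-2)$. So the terms other than $\nu$ contribute $\sum_{n=3}^N(-1)^n(N-n+1)=1-\ce{N/2}$, and we obtain (a).
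\end{proof}

We call $e,\nu,\nu e,\rho_n,\rho^*,\rho_n^*$ the \emph{sieve functions}. The functions $e^+$ and $\rho_n^+$ will serve only for upper bounds. Table \ref{table} assigns a weight $\omega(\varphi)$ to each function. For $(a,b)\in\cO^2$ with $\Delta\ne0$, put
\[
\omega_v(a,b)=\begin{cases}\fl{3v(\Delta)/4}&\text{if }r=0,\\0&\text{if }r=\frac13,\\2&\text{if }r=\frac12\text{ or }\frac23,\\4+\omega_v(\varpi^{-2\fl r}a,\varpi^{-3\fl r}b)&\text{if }r\ge1.\end{cases}
\]

\begin{lem}\label{lem:primal}
Let $\varphi$ be a function of weight $\omega$ in table \ref{table}. It is invariant under $\varpi^{O(\omega)}V(\cO)$, and
\[
|\varphi|\ll Q,\quad\Orb|\varphi|\ll(1+v(\Delta))Q^{\fl{r/2}},\quad\int|\varphi|\ll Q^{-\omega-1},\quad\int|\varphi||c_4|^{-1/2}\ll\omega^2Q^{-\omega-1},
\]
except that the last bound is multiplied by $Q^{1/2}$ for $\rho^*$ and $\rho_n^*$. A sieve function vanishes on separable forms with $\omega_v(a,b)<\omega$.
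\end{lem}

\begin{proof}
The invariance and the first two bounds follow from the definitions and lemma \ref{lem:tree}. On the support of $e$ or $\nu$ we have $r\ge\frac12$, or $r=0$ and $v(\Delta)\ge2$. On that of $\nu e$ we have $r\ge\frac23$, or $r=0$ and $v(\Delta)\ge3$. We have $r\ge\frac12$ for $e^+$, and $r\ge1$ for $\rho^*$. For $\rho_n$ and $\rho_n^+$ we have $r=0$ and $v(\Delta)\ge n$, and for $\rho_n^*$ we have $r=1$ and $v(\Delta)=n+6$. This gives the last assertion.

The pairs $(a,b)$ with $r=0$ and $v(\Delta)\ge n$ have measure $\ll Q^{-n}$, and those with $r\ge\frac12$ have measure $Q^{-3}$. Replacing $f$ by $\varpi f$ multiplies measures by $Q^{-5}$. Now apply \eqref{eq:jac}, \eqref{eq:period} and lemma \ref{lem:tree}.
\end{proof}

\subsection{Fourier transforms}

We use the invariant pairing $\langle f,f'\rangle=\sum(-1)^i\binom4i^{-1}c_ic'_{4-i}$ and an additive character of conductor $\cO$. The dual of $[n_0,\dots,n_4]$ is $[-n_4,\dots,-n_0]$. For $j\in\frac12\mathbb Z$, define a function of the invariants by
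\[
\mu_j=(1+v(\Delta)+6j)\,Q^{\fl{r+j}}\,\one_{r\ge-j}.
\]
For integral $j$, let $\mu_j^\flat$ be its restriction to the set where $r<1-j$ and $v(b)>-3j$. Then $\mu_j\ll\mu_j^\flat+Q\mu_{j-1}$ wherever $v(b)>-3j$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|l}
$\varphi$&$\omega(\varphi)$&bound for $\Orb|\widehat\varphi|$\\\hline
$e$&$1$&$Q^{-3}\mu_1^\flat+Q^{-2}\mu_0$\\
$e^+$&$2$&$Q^{-4}\mu_1$\\
$\nu$&$1$&$Q^{-7/2}\mu_1+Q^{-3}\mu_1^\flat+Q^{-5/2}\mu_{1/2}+Q^{-2}\mu_0$\\
$\nu e$&$2$&$Q^{-9/2}\mu_{3/2}+Q^{-7/2}\mu_1$\\
$\rho_n$, $\rho_n^+$ \ ($n=2m$)&$\fl{3n/4}$, \ $n-1$&$Q^{-n-1}\mu_m^\flat+Q^{-n}\mu_{m-1}$\\
$\rho_n$, $\rho_n^+$ \ ($n=2m+1$)&$\fl{3n/4}$, \ $n-1$&$Q^{-n-2}\mu_{m+1/2}+Q^{-n-1}\mu_m$\\
$\rho^*$&$4$&$Q^{-6}\mu_3$\\
$\rho_n^*$&$4+\fl{3n/4}$&$Q^{-n-5}\mu_{\ce{n/2}+2}$
\end{tabular}
\caption{Weights and Fourier transforms.}\label{table}
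\end{table}

\begin{lem}\label{lem:lattices}
The orbital integrals of the indicator functions of the following lattices are bounded, up to a constant, as shown:
\[
\begin{array}{ll@{\qquad\quad}ll}
V_1=[0,0,0,0,0]:&\mu_0,&V_4=[0,1,1,1,1]:&Q^{-1}\mu_{-1/2}+\mu_{-1},\\[2pt]
V_2=[-1,0,0,1,1]:&Q^{-1}\mu_0,&V_5=[0,1,2,1,1]:&Q^{-2}\mu_{-1/2}+Q^{-1}\mu_{-1}.\\[2pt]
V_3=[0,0,1,0,0]:&Q^{-1}\mu_0+\mu_{-1},
\end{array}
\]
\end{lem}

\begin{proof}
For $V_1$ this is lemma \ref{lem:tree}. If $\gamma f\in V_2$, then $r\ge0$ and $\gamma$ determines an oriented edge joining two models of $\varpi f$. Each oriented edge accounts for volume $1/(Q+1)$, and $\fl{(r+1)/2}\le\fl r$. This proves the bound for $V_2$.

The representation $V$ is irreducible in characteristic at least $5$. So if $f$ is integral with nonzero reduction, then $c_2(\gamma f)$ is a nonzero polynomial in $\gamma$ modulo $\varpi$. Hence the $G(\cO)$-average of $\one_{V_3}$ is $\ll Q^{-1}\one_{V_1}+\one_{\varpi V_1}$. The same holds for $V_4$, since the quadruple root must be sent to $x=0$. On $V_4$ we have $r\ge\frac12$, and then $\fl{r/2}\le\fl{r-\frac12}$.

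Finally, the substitutions $y\mapsto y+ux$ with $u\in\cO$ preserve $V_4$ and replace $c_2$ by $c_2+3c_3u+6c_4u^2$. The average of $\one_{V_5}$ over them is at most $2Q^{-1}\one_{V_4}+\one_{[0,1,2,2,2]}$, and $[0,1,2,2,2]\subset\varpi V_2$.
\end{proof}

\begin{prop}\label{prop:fourier}
The bounds in table \ref{table} hold, up to an absolute constant.
\end{prop}

\begin{proof}
Suppose that $\varphi$ is the $G(\cO)$-average of a function $\varphi'$ invariant under a lattice with dual $V'$. Then $\Orb|\widehat\varphi|\le\|\varphi'\|_1\Orb\one_{V'}$. With lemma \ref{lem:lattices}, this handles all functions except $\nu$ and $\nu e$, as follows.

For $e$ and $e^+$ the norms are $\ll Q^{-2}$ and $\ll Q^{-3}$, and both dual lattices lie in $\varpi^{-1}V_2$. On the first, which is $[-2,-1,0,0,0]$, we have $v(b)\ge-2$.

For $\rho_n$ and $\rho_n^+$ with $n\ge4$, the norm is $\ll Q^{-n}$. By \eqref{eq:box} the dual lattice is $[-J,-J',-1,-I',-I]$. It lies in $\varpi^{-m}V_3$, $\varpi^{-m}V_2$ or $\varpi^{-m-1}V_5$ according as $(I,J)$ is $(m,m)$, $(m-1,m+1)$ or $(m,m+1)$. On it $v(b)\ge-n-1$, which exceeds $-3m$ for even $n$. For $\rho_3^+$, write $\one_U=\one_{[1,1,0,1,2]}-\one_{[1,1,1,1,2]}$. The two parts give norms $\ll Q^{-3}$ and $\ll Q^{-4}$, and dual lattices $\varpi^{-2}V_5$ and $\varpi^{-2}V_4$.

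Each constituent of $\rho^*$ is the average of a function of norm $\ll Q^{-5}$ invariant under $[2,2,3,3,4]$, whose dual is $\varpi^{-3}V_2$. For $\rho_n^*$ the norm is $\ll Q^{-n-5}$, and the dual lattice lies in $\varpi^{-\ce{n/2}-2}V_1$ or $\varpi^{-\ce{n/2}-2}V_2$.

The function $\widehat\nu$ is supported on $\varpi^{-1}V_1$. Its value at $\varpi^{-1}f$ is $\frac12Q^{-5}(\mathfrak g-1)$, where $\mathfrak g$ is the Gauss sum of the ternary quadratic form $R\mapsto u_0\langle R^2,f\rangle$ over the residue field. If this form has rank $t$, then $|\mathfrak g|=Q^{3-t/2}$. Its matrix is the catalecticant of $f$, whose determinant is a unit times $b$. So rank at most two forces $\varpi\mid b$. Rank one forces $\bar f$ to have a quadruple root, so that $r(f)\ge\frac12$, and rank zero forces $\bar f=0$. Lemma \ref{lem:tree} now gives the four terms.

Lastly, $\nu e$ is the sum of $Q+1$ translates of the indicator function of the forms in $[0,0,0,1,2]$ that reduce to $u_0x^2R^2$, with $R$ a nonzero linear form. The Fourier transform of this indicator function is supported on $\varpi^{-2}V_4$. There it equals $\frac12Q^{-6}(\mathfrak g-1)$, with $\mathfrak g$ the Gauss sum of a binary quadratic form. We have $|\mathfrak g|\le Q^{3/2}$ outside $[-2,-1,0,0,0]$ and $|\mathfrak g|=Q^2$ on it. Now apply lemma \ref{lem:lattices}.
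\end{proof}

\section{A Poisson formula}\label{sec:poisson}

\subsection{Truncation}

Let $\cM$ be a line bundle and $Y=q^{\deg\cM}$. Represent $\cM$ by an idele $m$, so that $H^0(\cM)=\{c\in K:m_vc\in\cO_v\text{ for all }v\}$. We may take $m$ to be a unit outside a fixed finite set of places, and to be a square if $\cM$ is. Let $\varphi_v$ be $G(\cO_v)$-invariant Schwartz functions, equal to $\one_{V(\cO_v)}$ outside a finite set $\Sigma$. Put
\begin{equation}\label{eq:Phi}
\Phi(f)=\prod_v\varphi_v(m_vf),\qquad N(\Phi)=\sum_f\frac1{|E_{a,b}[2](K)|}\prod_v\Orb\varphi_v(m_vf),
\end{equation}
where the sum is over the separable $G(K)$-orbits in $V(K)$. For the self-dual measure, $\widehat\Phi$ is $q^{5-5g}Y^5$ times the function built in the same way from the $\widehat\varphi_v$ and $\Omega_C^1\otimes\cM^{-1}$. Let $\eta=\chi(v)q_v^{-1/2}$ if $\chi$ is unramified at $v$, and $\eta=0$ otherwise. Define
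\[
A_v(\varphi)=\int_{K_v^2}\Orb\varphi(f_{a,b})\,da\,db,\qquad B_v(\varphi,\chi)=(1-\eta)\Mass(P_{\chi_v}\Orb\varphi).
\]
We have $A_v(\varphi)\ll\int|\varphi|$ by \eqref{eq:jac}. By \eqref{eq:period}, $B_v(\one_{V(\cO_v)},\chi)$ is $1$ if $\chi$ is unramified at $v$, and $0$ otherwise.

\begin{prop}\label{prop:poisson}
With the functionals $\Sing$ and $\Nil$ defined in the proof,
\[
N(\Phi)+\Sing(\Phi)+\Nil(\Phi)=N(\widehat\Phi)+\Sing(\widehat\Phi)+\Nil(\widehat\Phi),
\]
and
\begin{multline}\label{eq:mainterm}
\Nil(\widehat\Phi)=q^{2-2g}Y^5\Big(2\zeta_K(2)\prod_v\int\varphi_v+\prod_vA_v(\varphi_v)\Big)\\+\tfrac12q^{3-3g}Y^{9/2}\sum_\chi\chi(m)L(\tfrac12,\chi)\prod_vB_v(\varphi_v,\chi).
\end{multline}
\end{prop}

\begin{proof}
Let $n_u$ be the substitution $y\mapsto y+ux$, and let $h_t\in T$ act by $c_i\mapsto t^{2-i}c_i$. Write $\gamma\in G(\A)$ as $\gamma_0n_uh_t$ with $\gamma_0\in\prod G(\cO_v)$. Then $d\gamma=q^{g-1}d\gamma_0\,du\,d^\times t$, where $du$ is self-dual and $\prod\cO_v^\times$ has volume one. Define the degree of the point $x=0$ relative to $\gamma$ to be $-\log_q|t|$, and extend this to $\PP^1(K)$ by $G(K)$-equivariance. It is the degree of the corresponding Borel reduction of the $G$-bundle given by $\gamma$. At most one point has positive degree.

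Let $\mathcal B_\tau\subset G(\A)/G(K)$ be the compact set where all points have degree at most $\tau$. We integrate the Poisson formula $\sum_f\Phi(\gamma f)=\sum_f\widehat\Phi(\gamma f)$ over $\mathcal B_\tau$, and sort the forms $f\in V(K)$ by the multiplicities of their roots. We will see that for large integers $\tau$ each part is a linear combination of functions $\tau^iq^{j\tau}$. The asserted identity is the equality of the \emph{constant terms}, those with $i=j=0$.

For large $\tau$, if $\Phi(\gamma f)\ne0$ then any point of degree greater than $\tau$ is a multiple root of $f$. Indeed, if the point is $x=0$, the product formula forces $c_4=0$ and then $c_3=0$. So the separable forms contribute $N(\Phi)$.

The complement of $\mathcal B_\tau$ has volume proportional to $q^{-\tau}$. The form $0$ thus gives the constant term $|\Bun_G(k)|\Phi(0)$, where $|\Bun_G(k)|=2q^{3g-3}\zeta_K(2)$ because $G$ has Tamagawa number $2$.

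A form of type $(4)$, $(1,3)$ or $(1,1,2)$ has a unique multiple root, which we move to $x=0$. These three types unfold to
\[
q^{g-1}\int_{\A^\times/K^\times}|t|\sum_{w\in K^\times}\Phi(t^2wx^4)\,d^\times t,\qquad
q^{g-1}\int_{\A^\times}|t|^{-1}\int_\A\Phi(ux^4+tx^3y)\,du\,d^\times t,
\]
\[
\sum_{c\in K^\times}\int_{\A^\times/K^\times}\sum_{w\in K^\times}\psi_c(t^2w)\,d^\times t,\qquad\text{where }\psi_c(w)=q^{g-1}\int_\A\Phi\big(n_u(wx^4+cx^2y^2)\big)\,du,
\]
each restricted to $|t|\ge q^{-\tau}$. The integral over $|t|=q^{-n}$ vanishes for very negative $n$. For large $n$ it is a combination of two exponentials in $n$, by Poisson summation on $K$.

Let $\cZ(s,\chi,\psi)=\int_{\A^\times}\psi(t)\chi(t)|t|^sd^\times t$ be Tate's zeta integral, continued to a rational function of $q^{-s}$. On $\A^\times/K^\times$ we have $\int F(t^2)d^\times t=\frac12\sum_\chi\int F(t)\chi(t)d^\times t$. Summing the geometric series, we find the constant terms of the first two integrals. Together with that of the form $0$, they make up
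\begin{multline}\label{eq:nil}
\Nil(\Phi)=|\Bun_G(k)|\Phi(0)+q^{g-1}\cZ\Big(-1,1,\ t\mapsto\int_\A\Phi(ux^4+tx^3y)du\Big)\\+\tfrac12q^{g-1}\sum_\chi\cZ\big(\tfrac12,\chi,\ t\mapsto\Phi(tx^4)\big).
\end{multline}

Every remaining form has the invariants of $cx^2y^2$ for a unique $c\in K^\times$, and only finitely many $c$ occur. We define $\Sing(\Phi)$ as the sum over $c$ of the following three constant terms.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] Type $(1,1,2)$. The function $\sum_\chi\cZ(s,\chi,\psi_c)$ has at most a simple pole at $s=0$. The constant term is a fixed linear combination of its Laurent coefficients of orders $-1$ and $0$.
\item[(ii)] Type $(2,2)$ with rational roots. This is the orbit of $cx^2y^2$, whose stabilizer is the normalizer of $T$. Relative to $n_uh_t$, the degrees of the two roots add up to $-2n(u)$, where $n(u)$ is the degree of the polar divisor of $u$. The integral is therefore a fixed multiple of $\int_\A\Phi(n_u\,cx^2y^2)(2\tau+1+2n(u))\,du$.
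\item[(iii)] Type $(2,2)$ with roots in a quadratic extension $K'$. There is one orbit for each $K'$, with connected stabilizer $T'=\operatorname{Res}_{K'/K}\mathbb G_m/\mathbb G_m$. It contributes $\frac12\operatorname{vol}(T'(\A)/T'(K))\int_{G(\A)/T'(\A)}\Phi(\gamma f)d\gamma$, independently of $\tau$.
\end{enumerate}

To prove \eqref{eq:mainterm}, apply \eqref{eq:nil} to $\widehat\Phi$ and use Tate's functional equation $\cZ(s,\chi,\widehat\psi)=\cZ(1-s,\chi,\psi)$. The first term is immediate. The function $t\mapsto\widehat\Phi(tx^4)$ is the Fourier transform of $c_4\mapsto\int\Phi\,dc_0\cdots dc_3$. With \eqref{eq:period} this gives the sum over $\chi$. In the same way, the middle term becomes
\[
q^{2-2g}Y^5\prod_v\int\varphi_v(c_0,c_1,c_2,c_3,0)\,|c_3|^2\,dc_0\,dc_1\,dc_2\,d^\times c_3.
\]
The substitution $f=n_uh_t\big(x(y^3+ax^2y+bx^3)\big)$ identifies the local factor with $A_v(\varphi_v)$. It equals $(1-q_v^{-2})^{-1}$ outside $\Sigma$.
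\end{proof}

\subsection{The singular terms}

For an effective divisor $S=\sum S_vv$, put $w_\Sigma(S)=\prod_{v\in\Sigma}q_v^{S_v}\prod_{v\notin\Sigma}q_v^{\fl{S_v/2}}$. If $\deg\Sigma=O(d)$, the Euler product shows that $\sum_Sw_\Sigma(S)|S|^{-1-\eps}\lesssim1$. Hence
\begin{equation}\label{eq:weights}
\sum_{\deg S=n}w_\Sigma(S)\lesssim q^n\qquad\text{for }n=O(d).
\end{equation}

\begin{prop}\label{prop:sing}
For $v\in\Sigma$, suppose that $\varphi_v$ is supported on $\varpi^{-n_v}V(\cO_v)$ and invariant under $\varpi^{n_v}V(\cO_v)$, with $n_v\ge1$. Suppose that $\Orb|\varphi_v|$ is bounded by a sum of $O(1)$ terms $W_v\mu_{j_v}$ with $j_v=O(n_v)$. If $\deg\cM$ and $\sum n_v\deg v$ are $O(d)$, then
\[
\Sing(\Phi)\lesssim|\Sigma|^{1/2}\sum\Big(Y\prod_{v\in\Sigma}q_v^{\fl{j_v}}\Big)^{3/2}\prod_{v\in\Sigma}W_v,
\]
where the sum is over the choices of one term at each $v\in\Sigma$.
\end{prop}

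\begin{proof}
Fix $c\in K^\times$. Put $l_v=1+n_v+|v(m_vc)|$, with $n_v=0$ outside $\Sigma$. Let $b_v(c)$ be our bound for $\Orb|\varphi_v|$ evaluated at $r=v(m_vc)$, with the factors involving $v(\Delta)$ omitted. Outside $\Sigma$ we use the bound of lemma \ref{lem:tree}.

Let $f\in\varpi^{-O(l_v)}V(\cO_v)$ have the invariants of $m_vc\,x^2y^2$. We claim that the sum of $|\varphi_v(\gamma f)|$ over the vertices within distance $O(l_v)$ of the origin is $\ll l_vb_v(c)$. To see this, take $f_1\in V(\cO_v)$ of unit discriminant. For $n$ greater than a suitable $n'=O(l_v)$, replacing $f$ by $f+\varpi^nf_1$ changes neither the sum nor $r$. The polynomial $\Delta(f+\lambda f_1)$ has degree $6$ and unit leading coefficient. Among seven consecutive $n$, one is not the valuation of any of its roots, and then $v(\Delta(f+\varpi^nf_1))\le6n$. The bound for separable orbital integrals now proves the claim.

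The claim applies to each local integral in (i)--(iii). In (i) and (ii), and at the places split in $K'$ in (iii), the coefficients of $n_u(wx^4+m_vc\,x^2y^2)$ show that $v(u),v(w)\ge-O(l_v)$ on the support. At a nonsplit place, give $T'(K_v)$ volume one and take $f$ to be a multiple of $(x^2-\delta y^2)^2$ with $v(\delta)\in\{0,1\}$. Beyond the first step, its valuation drops by $2$ with each step from the origin, so the claim again applies.

At a place outside $\Sigma$ where $m_vc$ is a unit, the local factor of $\psi_c$ is $w\mapsto\one_{\cO_v}(m_vw)$. There $K'$ must be unramified, and the local integrals in (ii) and (iii) equal one. Let $R$ be the norm of the set of all other places. Then only $\lesssim1$ characters $\chi$ and fields $K'$ occur, all of conductor at most $R$.

We bound (i) by Cauchy's formula on the circle $|s|=\eps$. The local factor of $\psi_c$ is constant for $v(m_vw)\ge n_v$. So each local zeta integral divided by its $L$-factor is $\ll l_v^2q_v^{O(\eps l_v)}b_v(c)$, and $L(s,\chi)\ll R^{1/2+2\eps}$ by \eqref{eq:lindelof}. In (ii) we have $n(u)=O(d)$ on the support. In (iii) the volume is $\ll$ the class number of $K'$, which is $\lesssim R^{1/2}$ by \eqref{eq:lindelof}. Altogether $c$ contributes $\lesssim R^{1/2}\prod_vb_v(c)$.

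Expand this product, fix a term, and put $Z=Y\prod q_v^{\fl{j_v}}$. The term vanishes unless $c$ is a section of $\cM(\sum\fl{j_v}v)$. If $S$ is the divisor of this section, the term is $w_\Sigma(S)\prod W_v$, and $R\le|\Sigma|Z$. Summing over $c$ by \eqref{eq:weights} finishes the proof.
\end{proof}

A \emph{modulus} $\fm$ is a finite set $\Sigma$ together with a function $\varphi_v$ from table \ref{table} for each $v\in\Sigma$. We write $\Phi_\fm$ for the function \eqref{eq:Phi}, and put
\[
|\fm|=\prod_{v\in\Sigma}q_v^{\omega(\varphi_v)},\qquad\rad\fm=|\Sigma|.
\]
A \emph{sieve modulus} is one made of sieve functions.

\begin{cor}\label{cor:primal}
If $\deg\cM$ and $\log|\fm|$ are $O(d)$, then
\[
|\Sing(\Phi_\fm)|+|\Nil(\Phi_\fm)|\lesssim Y^{3/2}(\rad\fm)^{1/2}+Y^{1/2}\rad\fm+\prod_{v\in\Sigma}\|\widehat\varphi_v\|_1.
\]
\end{cor}

\begin{proof}
For $\Sing$, use proposition \ref{prop:sing} with $\Orb|\varphi_v|\ll\mu_0$. The sum over $\chi$ in \eqref{eq:nil} is $\lesssim Y^{1/2}\prod\sup|\varphi_v|$ by \eqref{eq:lindelof}. The other two terms of \eqref{eq:nil} are $\lesssim\prod\|\widehat\varphi_v\|_1$, by \eqref{eq:mainterm} applied to $\widehat\Phi_\fm$.
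\end{proof}

\section{Estimates for the sieve}\label{sec:density}

\subsection{Unramified classes}

For $(a,b)\in K^2$ with $\Delta\ne0$, let $h(a,b)$ be the number of classes in $H^1(K,E_{a,b}[2])$ that vanish on every inertia group. It depends only on the cubic algebra $K'=K[x]/(x^3+ax+b)$. Each local group $H^1(K_v,E_{a,b}[2])$ has at most $16$ elements. So if $\Sigma'$ is a set of places of degree $O(d)$, there are $\lesssim h(a,b)$ classes unramified outside $\Sigma'$, and $\gtrsim h(a,b)$ of these are trivial at every place of $\Sigma'$.

We use this in both directions, with $\Sigma'$ consisting of $\Sigma$ and the places where $m_v$ or $m_v^6\Delta$ is not a unit. First, an integral form with unit discriminant has an unramified class. So for given $(a,b)$, only $\lesssim h(a,b)$ orbits contribute to $N(\Phi)$. Second, suppose $(a,b)\in H^0(\cM^2)\times H^0(\cM^3)$. An unramified class trivial on $\Sigma'$ lies in $\Sel_2(E_{a,b})$, so it comes from a form, and this form has a model outside $\Sigma$ by proposition \ref{prop:insoluble}. Hence:
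\begin{equation}\label{eq:lower}
\parbox{0.85\textwidth}{if $\varphi_v\ge0$ and $\Orb\varphi_v(m_vf_{a,b})\ge1$ for all $v\in\Sigma$, then the orbits with invariants $(a,b)$ contribute $\gtrsim h(a,b)$ to $N(\Phi)$.}
\end{equation}

\begin{lem}\label{lem:h}
If $K'$ is not a field and its discriminant has degree $O(d)$, then $h\lesssim1$. The sum of $h$ over the cubic fields $K'$ with discriminant of norm at most $X$ is $\ll X^{1+\eps}$.
\end{lem}

\begin{proof}
In the first case $E_{a,b}[2]$ is an extension of $\mathbb Z/2$ by $\mathbb Z/2$, and there are $\lesssim1$ quadratic characters unramified outside the discriminant.

If $K'$ has Galois group $S_3$, then $H^1(S_3,E_{a,b}[2])=0$. So the torsor of a nonzero unramified class is an $S_4$-quartic field. This field has the same discriminant as $K'$, and it determines both $K'$ and the class. By \cite[Theorem 1]{BSW1}, there are $O(X)$ quartic $S_4$-extensions of $K$ with discriminant of norm at most $X$.

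There are $\ll X^{1/2+\eps}$ cyclic cubic fields, by class field theory. As $E_{a,b}[2]$ is a direct summand of the module induced from $\mathbb Z/2$ on $K'$, the number $h$ is at most twice the class number of $K'$, which is $\ll X^{1/2+\eps}$.
\end{proof}

The \emph{content} of a pair of sections $(a,b)$ is the largest effective divisor $S$ such that $a$ vanishes on $2S$ and $b$ vanishes on $3S$. The pair is \emph{primitive} if $S=0$.

\begin{prop}\label{prop:dualcount}
Let $\cN$ be a line bundle, $D$ a reduced effective divisor and $\Sigma$ a set of places, all of degree $O(d)$. Put $Z=q^{\deg\cN}$. Then
\[
\sum_{(a,b)}h(a,b)\,w_\Sigma(S)\lesssim(Z^5+Z)|D|^2,
\]
where $(a,b)$ runs over $H^0(\cN^2(D))\times H^0(\cN^3(D))$ with $\Delta\ne0$, and $S$ is its content.
\end{prop}

\begin{proof}
First omit the weight $w_\Sigma$ and assume $\deg\cN>2g-2$. Take $\cM=\cN(D)$, and let $\fm$ consist of $e^+$ at the places of $D$. Viewed as sections of $\cM^2$ and $\cM^3$, our pairs have $v(a)\ge1$ and $v(b)\ge2$ on $D$. By \eqref{eq:lower}, the sum is $\lesssim N(\Phi_\fm)$.

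On the support of $\widehat{e^+}$ we have $r\ge-1$. So the invariants of a rational form contributing to the dual side are sections of powers of $\Omega_C^1\otimes\cN^{-1}$, and they vanish. Thus $N(\widehat\Phi_\fm)=\Sing(\widehat\Phi_\fm)=0$. We have $\|\widehat{e^+}\|_1\le q_v+1$ and $Y=Z|D|$. Proposition \ref{prop:poisson}, lemma \ref{lem:primal} and corollary \ref{cor:primal} give
\[
N(\Phi_\fm)\lesssim Y^5|D|^{-3}+Y^{3/2}|D|^{1/2}+Y^{1/2}|D|+|D|\ll Z^5|D|^2.
\]

Now let $p(n)$ be the sum of $h$ over the primitive pairs for all $\cN$ of degree $n$. Let $a_j$ be the number of effective divisors of degree $j$, so that $a_j\gg q^j$ for large $j$. Removing the content does not change $h$, so we have shown that $\sum_ja_jp(n-j)\lesssim q^{5n}|D|^2$ for $n>2g-2$. We use the term $j=0$ for large $n$, and all terms for one fixed large $n$. This gives $p(n)\lesssim(q^{5n}+q^n)|D|^2$ for every $n=O(d)$. By \eqref{eq:weights}, the weighted sum is $\lesssim\sum_jq^jp(\deg\cN-j)$, which has $O(d)$ nonzero terms.
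\end{proof}

\subsection{Small moduli}

From now on $0\le\deg\cM\le2d$. Define
\[
\theta(e)=\theta(e^+)=2,\qquad\theta(\rho^+_{2m})=3m-1,\qquad\theta(\rho^+_{2m+1})=3m.
\]

\begin{prop}\label{prop:small}
We have $\sum_\fm|N(\Phi_\fm)-\Nil(\widehat\Phi_\fm)|\lesssim Y^{18/5}$, where $\fm$ runs over either of the following sets.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[\rm(A)] The sieve moduli with $|\fm|\le Y^{7/5}$.
\item[\rm(B)] The moduli made of $e$, $e^+$, $\rho_n^+$ with $\rad\fm\le Y^{7/5}$ and $\prod q_v^{\theta(\varphi_v)}\le Y^{18/5}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write a summand in table \ref{table} as $Q^{-w}\mu_{i+\delta/2}$ or $Q^{-w}\mu_i^\flat$, with $i\in\mathbb Z$ and $\delta\in\{0,1\}$. Put $\iota=1$ in the first case, and $\iota=\delta=0$ in the second. The following inequalities can be read off the table, row by row:
\begin{align}
&\tfrac32i+\tfrac32-w\le0;\label{eq:i1}\\
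&2i+\delta+1-w\le\tfrac14\omega\ \text{ in (A)},\qquad 2i+\delta+1-w\le0\ \text{ in (B)};\label{eq:i2}\\
&5i+\tfrac{10}3\delta+\iota-w\le\tfrac52\omega\ \text{ in (A)};\label{eq:i3}\\
&5i+2\delta+\iota-w\le\theta\quad\text{and}\quad2i+\tfrac73\delta+1-w\le\tfrac13\ \text{ in (B)}.\label{eq:i4}
\end{align}
A \emph{term} is a modulus together with a choice of one summand at each of its places. There are $\lesssim1$ terms with a given set $\Sigma$. So a sum $\sum F$ over terms is $\lesssim\max(F\cdot\rad\fm)$. To a term we attach
\[
W=\prod q_v^{-w},\qquad D=\sum\delta_vv,\qquad\cN=\Omega_C^1\otimes\cM^{-1}\big(\textstyle\sum i_vv\big),\qquad Z=q^{\deg\cN}\asymp Y^{-1}\prod q_v^i.
\]
We bound in turn the four error terms of proposition \ref{prop:poisson}.

\paragraph{The terms $\Sing(\Phi_\fm)$ and $\Nil(\Phi_\fm)$.} Since $\rad\fm\le Y^{7/5}$, the first two terms in corollary \ref{cor:primal} add up to $\lesssim Y^{3/2+21/10}+Y^{1/2+14/5}\ll Y^{18/5}$. By \eqref{eq:jac}, a summand in the table contributes $\ll Q^{5i+2\delta+\iota-1-w}$ to $\|\widehat\varphi\|_1$. So the third term adds up to $\lesssim Y^{18/5}$, by \eqref{eq:i3} and \eqref{eq:i4}.

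\paragraph{The term $\Sing(\widehat\Phi_\fm)$.} By proposition \ref{prop:sing}, each term contributes $\lesssim Y^5WZ^{3/2}(\rad\fm)^{1/2}$. The total is $\lesssim Y^{7/2}$ by \eqref{eq:i1}.

\paragraph{The term $N(\widehat\Phi_\fm)$.} The conditions $r\ge-i-\delta/2$ on $\Sigma$ and $r\ge0$ elsewhere say that $(a,b)\in H^0(\cN^2(D))\times H^0(\cN^3(D))$. The content $S$ of this pair has $S_v=\fl{r+i+\delta/2}$ on $\Sigma$. So a term contributes
\[
\lesssim Y^5W\sum_{(a,b)}h(a,b)\,w_\Sigma(S),
\]
where, at the places with $\iota=0$, the section $b$ vanishes and $S_v=0$.

For $b=0$ we have $h\lesssim1$, and the sum is $\lesssim Z^2|D|$ by \eqref{eq:weights}. By \eqref{eq:i2}, these pairs contribute $\lesssim Y^{3+7/20}$ in total.

Pairs with $b\ne0$ exist only if $Z^3|D|\ge1$. Fix the part of the term at the places with $\iota=1$. Fix also $W$ and the class of $\cN$, for which there are $\lesssim1$ choices. For a given $(a,b)$ there are then $\lesssim1$ ways to complete the term, since the remaining places are zeros of $b$. These places do not affect $w_\Sigma(S)$. By proposition \ref{prop:dualcount}, the total contribution of $b\ne0$ is therefore
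\[
\lesssim\max\ Y^5W(Z^5+Z)|D|^2\prod q_v^{\iota},
\]
the maximum being over the terms with $Z^3|D|\ge1$. In case (A) we use $Z\le Z^5|D|^{4/3}$, and \eqref{eq:i3} bounds the maximum by $|\fm|^{5/2}\le Y^{7/2}$. In case (B) we use $Z\le Z^2|D|^{1/3}$, and \eqref{eq:i4} bounds it by $Y^{18/5}+Y^{3+7/15}$.
\end{proof}

\subsection{Large moduli}

For $(a,b)\in H^0(\cM^2)\times H^0(\cM^3)$ with $\Delta\ne0$, put $\Omega(a,b)=\prod_vq_v^{\omega_v(a,b)}$, computed in local trivializations of $\cM$.

\begin{prop}\label{prop:tail}
For every $M>0$, the sum of $h(a,b)$ over the primitive pairs with $\Omega(a,b)>M$ is $\lesssim Y^5/M+Y^{18/5}$.
\end{prop}

\begin{proof}
A reducible cubic is $(x+c)(x^2-cx+c')$ with $c\in H^0(\cM)$ and $c'\in H^0(\cM^2)$. By lemma \ref{lem:h}, these contribute $\lesssim Y^3$. For the other pairs, let $\xi$ be a root of $x^3+ax+b$ in the cubic field $K'$.

Let $I=\prod q_v^{p_v}$ be the index of the order generated by $\xi$, so that the discriminant of $K'$ has norm $Y^6/I^2$. Ramification is tame. Thus $p_v=\fl{v(\Delta)/2}$ if $r=0$, while $p_v=0$ if $r=\frac13$ and $p_v=1$ if $r=\frac12$ or $\frac23$. Let $D$ be the set of places where $r\in\{\frac12,\frac23\}$, or where $r=0$ and $v(\Delta)\ge3$ is odd. These places divide the index and ramify in $K'$.

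\paragraph{Case 1: $I>Y^{6/5}$ and $I|D|>Y^{7/5}$.} Fix the numbers $I$ and $|D|$ and the field $K'$. Let $\mathcal T$ be the rank two bundle of integral elements of trace zero in $K'$. Then $\xi$ is a section of $\mathcal T\otimes\cM$, it vanishes nowhere because $(a,b)$ is primitive, and it determines $(a,b)$. At $v\in D$ it is a zero of the index form modulo $v$. This binary cubic form is nonzero modulo $v$, since it belongs to a maximal order. There are $\lesssim1$ choices for $D$ and for these zeros.

So $\xi$ is a section of one of $\lesssim1$ subsheaves $\mathcal T'\subset\mathcal T\otimes\cM$ of colength $\deg D$. We have $q^{\deg\mathcal T'}=I/(Y|D|)$. If $\mathcal T'$ has a nowhere vanishing section, it is an extension of $\det\mathcal T'$ by $\cO_C$, and so it has $\ll1+I/(Y|D|)$ sections. By lemma \ref{lem:h}, this case contributes
\[
\lesssim\frac{Y^6}{I^2}+\frac{Y^5}{I|D|}\ll Y^{18/5}.
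\]

\paragraph{Case 2: $I\le Y^{6/5}$ or $I|D|\le Y^{7/5}$.} Attach to $(a,b)$ a modulus $\fm$ supported where $\omega_v=\omega_v(a,b)$ is positive. Take $e^+$ if $r>0$, take $e$ if $r=0$ and $\omega_v=1$, and take $\rho^+_{\omega_v+1}$ if $r=0$ and $\omega_v\ge2$. Then $|\fm|=\Omega(a,b)$. The hypothesis of \eqref{eq:lower} holds: for $r>0$ the Weierstrass form lies in $[0,0,1,1,2]$, and for $r=0$ it is toric with $v(c_0)=0$ and $v(c_4)=v(\Delta)\ge\omega_v+1$.

At each place $\theta(\varphi_v)\le3p_v$. We also have $\theta(\varphi_v)\le\frac12(3\omega_v+1)$, which is at most $\frac52p_v$ for $v\notin D$ and at most $\frac52(p_v+1)$ for $v\in D$. Hence
\[
\prod q_v^{\theta(\varphi_v)}\le\min\big(I^3,(I|D|)^{5/2}\big)\le Y^{18/5},\qquad\rad\fm\le I\le Y^{7/5}.
\]
So this case contributes $\lesssim\sum N(\Phi_\fm)$, summed over the moduli in (B) with $|\fm|>M$. By \eqref{eq:mainterm} and lemma \ref{lem:primal}, $\Nil(\widehat\Phi_\fm)\lesssim Y^5/(|\fm|\rad\fm)$. Proposition \ref{prop:small} completes the proof.
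\end{proof}

\section{Counting}\label{sec:counting}

\subsection{The sieve}

Take $\cM=\cL^2$, with $m$ a square, so that $Y=q^{2d}$ and $\chi(m)=1$. There are $\ll Y^3$ pairs with $E_{a,b}[2](K)\ne0$, and each has $|\Sel_2(E_{a,b})|\lesssim1$ by lemma \ref{lem:h}. Multiplying out proposition \ref{prop:expansion} over all places, we get
\begin{equation}\label{eq:sieve}
\sum_{(a,b)\text{ minimal}}|\Sel_2(E_{a,b})|=\sum_\fm c_\fm N(\Phi_\fm)+O(Y^{3+\eps}).
\end{equation}
Here $\fm$ runs over the sieve moduli, and $c_\fm$ is the product of the coefficients in that proposition, so $|c_\fm|\le1$.

Put $M=Y^{7/5}$. By lemma \ref{lem:primal}, a pair $(a,b)$ contributes to $N(\Phi_\fm)$ for only $\lesssim1$ moduli, all with $|\fm|\le\Omega(a,b)$. If its content is $S$, each contribution is $\lesssim h(a,b)w_\emptyset(S)$. Removing the content gives a primitive pair for $\cM(-S)$ and divides $\Omega$ by $|S_{\rm red}|^4$. So proposition \ref{prop:tail} gives
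\[
\sum_{|\fm|>M}|N(\Phi_\fm)|\lesssim\sum_{|S|\le Y}w_\emptyset(S)\Big(\frac{Y^5|S_{\rm red}|^4}{M|S|^5}+\frac{Y^{18/5}}{|S|^{18/5}}\Big)\lesssim Y^{18/5}.
\]
For $|\fm|\le M$, proposition \ref{prop:small} lets us replace $N(\Phi_\fm)$ by $\Nil(\widehat\Phi_\fm)$. By \eqref{eq:lindelof}, \eqref{eq:mainterm} and lemma \ref{lem:primal}, every sieve modulus satisfies
\[
\Nil(\widehat\Phi_\fm)\ll\frac{|\fm|^\eps}{\rad\fm}\big(Y^5|\fm|^{-1}+Y^{9/2}|\fm|^{-7/8}\big),
\]
even with absolute values inside the sum over $\chi$. Here the exponent $7/8$ accounts for $\rho^*$ and $\rho_n^*$, which have weight at least $4$. Extending the sum to all $\fm$ therefore costs $\lesssim Y^{18/5}$.

The complete sum $\sum c_\fm\Nil(\widehat\Phi_\fm)$ converges absolutely and factors into Euler products. It equals \eqref{eq:mainterm} with $\Orb\varphi_v$ replaced by $s_v$, and with $\int\varphi_v$ replaced by $(1-z^2)\Mass s_v$. Since $|E(K_v)/2E(K_v)|=|E(K_v)[2]|$, we have $\Mass s_v=1-z^{10}$. Weierstrass forms are soluble, so $A_v$ also becomes $1-z^{10}$. Hence the left side of \eqref{eq:sieve} is
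\begin{equation}\label{eq:final}
\frac{3q^{10d+2-2g}}{\zeta_K(10)}+\frac{q^{9d+3-3g}}2\sum_\chi L(\tfrac12,\chi)\prod_v(1-\eta)\Mass(P_{\chi_v}s_v)+O\big(q^{(36/5+\eps)d}\big).
\end{equation}

\subsection{The secondary constant}

\begin{prop}\label{prop:constant}
We have $(1-\eta)\Mass(P_{\chi_v}s_v)=\lambda_v(\chi)$.
\end{prop}

\begin{proof}
We work over $K_v$ and write $\chi$ for $\chi_v$. The function $s_v$ is $\one_{\ell\ge0}-\one_{\ell\ge2}$ minus the indicator functions of the classes (a)--(h).

Suppose that $\chi$ is unramified. The left side of \eqref{eq:period} is $1/(1-\eta)$ for $\one_{V(\cO)}$. It is $z^2/(1-\eta)$ for the lattice $[0,0,0,1,2]$, and $z^3/(1-\eta)$ for each of its $Q$ other translates, on which $c_4$ is equidistributed in $\cO$. Replacing $f$ by $\varpi^2f$ multiplies masses by $z^{10}$ and periods by $Q$. So \eqref{eq:euler} gives
\[
\Mass\big(P_\chi(\one_{\ell\ge0}-\one_{\ell\ge2})\big)=\frac{(1-z^2)(1-z^9)}{1-\eta}.
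\]
For ramified $\chi$ this mass is zero, since $f\mapsto u_0f$ changes the sign of $P_\chi$.

The next table gives the mass of each class and the mean of $P_\chi$ on it. In the toric cases $n=v(c_0c_4)$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{class}&\text{mass}&\text{mean period}\\\hline
\text{(a)},\ n\ge2\text{ even}&z^n(1-z)^2/4&\tfrac n2(1-z)\chi(u_0)+2\eta\\
\text{(b)}&z^2(1-z)/(4(1+z))&(1+z)\chi(u_0)\\
\text{(c)}&z^3(1-z)/2&\chi(u_0)+\eta\\
\text{(d)}&z^5(1-z)/8&2\chi(u_0)\\
\text{(e)}&z^5(1-z)(3+z+2z^2)/(8(1+z))&(1+z)Q\eta\\
\text{(f)},\ n\ge1&z^{n+5}(1-z)^2/4&\chi(u_0)+\big(1+\tfrac{n-1}2(1-z)\big)Q\eta\\
\text{(g)}&z^8(1-z)/2&\chi(u_0)+Q\eta\\
\text{(h)}&z^{10}(1-z)/2&2Q\eta
\end{array}
\]
The toric masses follow from \eqref{eq:jac} and \eqref{eq:boxorb}. By \eqref{eq:jac}, each other mass is the volume of the set of forms of the given shape, divided by $1-z^2$, and halved in the balanced cases. There are $Q+1$ positions for a quadruple root, $Q(Q-1)^2/4$ possible reductions in (b), and $Q(Q-1)^2(3Q^2+Q+2)/8$ in (e).

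For the periods, divide $\PP^1(K_v)$ according to $v(x)$. As in the proof of proposition \ref{prop:insoluble}, there is no cancellation, so $|f(x,1)|$ is constant on each piece. Since $f$ is insoluble, a value of even valuation has $\chi$ equal to $\chi(u_0)$. On values of odd valuation, $\chi$ has mean $Q^{1/2}\eta$. For ramified $\chi$ this mean is zero because the two square classes of odd valuation occur equally often in each row.

An anisotropic form has total measure $(1+z)Q^{\ell/2}$. For an Eisenstein form, the sets $|x|\ge1$ and $|x|<1$ have measures $Q^{\ell/2}$ and $Q^{(\ell-1)/2}$. For a balanced form both have measure $Q^{\ell/2}$. For a toric form, each value of $v(x)$ strictly between $-v(c_0)/2$ and $v(c_4)/2$ gives measure $(1-z)Q^{\ell/2}$. Each of the two remaining discs has measure $Q^{\ell/2}$ or $Q^{(\ell-1)/2}$, according as the corresponding $v(c_0)$ or $v(c_4)$ is even or odd. In (f) with $n$ even, the two parities are equally likely. This gives the last column.

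Multiplying the two columns and summing over the rows and over $n$, we obtain $\chi(u_0)\alpha_v+\eta\beta_v$. Finally, $\chi(u_0)$ is $1$ for unramified $\chi$ and $-1$ for ramified $\chi$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Insert proposition \ref{prop:constant} in \eqref{eq:final} and divide by \eqref{eq:curves}.
\end{proof}

\subsection{The sign of the secondary term}

Since $z\le\frac15$, the definitions give $\frac25z^2\le\alpha_v\le\frac12z^2$ and $0\le\beta_v\le\frac12z^2$. It follows that
\begin{equation}\label{eq:lambda-bounds}
1-2z^2\le\lambda_v(\chi)\le1\ \text{ if $\chi$ is unramified at $v$},\qquad0<\lambda_v(\chi)\le\tfrac12z^2\ \text{ otherwise}.
\end{equation}
By the Riemann hypothesis, $L(\frac12,\chi)\ge0$ for $\chi\ne1$, while $\zeta_K(\frac12)\le0$. So the trivial character is the only one that can make a negative contribution to \eqref{eq:kappa}.

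\begin{proof}[Proof of theorem \ref{thm:sign}]
Let $\chi_0$ be the character of the quadratic constant field extension. For $C=\PP^1$,
\[
\zeta_K(\tfrac12)=-\frac{\sqrt q}{(\sqrt q-1)^2},\qquad L(\tfrac12,\chi_0)=\frac{\sqrt q}{(\sqrt q+1)^2},
\]
and their sum is $-4q/(q-1)^2$. By \eqref{eq:lambda-bounds}, $\Lambda(1)\ge1-2\sum_vq_v^{-2}\ge1-3/q$ and $\Lambda(\chi_0)\le1$. As $(\sqrt q+1)^2\le q^{3/2}$ for $q\ge5$, these two characters contribute at most $-q/(q-1)^2$ to the sum in \eqref{eq:kappa}.

Any other $\chi$ has conductor of even degree $n\ge2$. There are at most $2q^{n+1}/(q-1)$ such characters for each $n$, and they satisfy $\Lambda(\chi)\le\frac12q^{-2n}$ and $L(\frac12,\chi)\le2^{n-2}$. Their total is at most $q/((q-1)(q^2-4))$, which is less than $q/(q-1)^2$. So $\kappa<0$.

Now let $g=1$, with $|C(k)|$ even and $q\ge19$. Then $\Pic(C)$ has at least two quadratic characters other than $1$ and $\chi_0$, and their $L$-functions equal $1$. The Hasse bound gives $\sum_vq_v^{-2}\le\sum_n(q^{n/2}+1)^2q^{-2n}<0.1$. So these characters contribute more than $1.6$. On the other hand $|\zeta_K(\frac12)|\le4\sqrt q/(\sqrt q-1)^2<1.55$. So $\kappa>0$.
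\end{proof}

\end{document}
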